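\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}
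\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}

\begin{document}
\title{Non-vanishing of modular $L$-functions over non-abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A/\Q$ be an elliptic curve, or more generally a quotient of a power of $J_0(N)$, with $L(A,1)\neq0$. For every non-trivial finite group $G$ whose order has only large prime factors, we construct infinitely many $G$-extensions $F/\Q$ with $L(A/F,1)\neq 0$. Both $A(F)$ and $\Sha(A/F)$ are then finite. The non-vanishing was proved for abelian $G$ by Fischer and Nordentoft. The new ingredient is a system of non-commutative congruences for the zeroes of anticyclotomic $p$-adic $L$-functions, valid at ordinary and supersingular primes alike.
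\end{abstract}
\maketitle

\section{Introduction}
Let $A/\Q$ be an abelian variety with $L(A,1)\neq 0$, and let $G$ be a finite group of odd order. Root numbers never force $L(A/F,1)$ to vanish for a Galois extension $F/\Q$ with group $G$, so one expects many such fields with $L(A/F,1)\neq0$ and $A(F)$ finite. This is an analytic form of the Diophantine stability problem of Mazur and Rubin \cite{MR}. Fischer and Nordentoft \cite{FN} recently solved it when $A$ is modular, $G$ is \emph{abelian}, and the prime factors of $|G|$ are large. The aim of this paper is to remove the hypothesis that $G$ is abelian.

Write $\mathcal{F}_G(X)$ for the set of $G$-extensions $F/\Q$ with $|\disc F|\leq X$, and put $a(G)=p/((p-1)|G|)$, where $p$ is the least prime factor of $|G|$.

\begin{theorem}\label{thm:abvar}
Let $A/\Q$ be a quotient of a power of $J_0(N)$ with $L(A,1)\neq0$. Let $G$ be any non-trivial finite group such that all prime factors of $|G|$ exceed a bound depending only on $A$. Then there are infinitely many $G$-extensions $F/\Q$ for which
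\begin{equation}\label{eq:goal}
L(A/F,1)\neq 0,\qquad |A(F)|<\infty,\qquad |\Sha(A/F)|<\infty .
\end{equation}
If $G$ is nilpotent, then \eqref{eq:goal} holds for $\gg X^{a(G)}(\log X)^{-\kappa}$ fields in $\mathcal{F}_G(X)$, for some $\kappa<1$.
\end{theorem}

The theorem applies to any product of rational elliptic curves of analytic rank $0$, with or without complex multiplication. The groups in question have odd order, so they are solvable \cite{FT}, and $L(A/F,s)$ is entire by cyclic base change. For a semistable curve the excluded primes are easy to list.

\begin{corollary}\label{cor:semistable}
Let $A/\Q$ be a semistable elliptic curve with conductor $N$, minimal discriminant $\Delta_A$ and $L(A,1)\neq0$. The conclusions of Theorem \ref{thm:abvar} hold for every non-trivial finite group of order prime to $210N\prod_{\ell\mid N}(\ell^2-1)v_\ell(\Delta_A)$.
\end{corollary}

Earlier work on Diophantine stability in non-abelian extensions concerns special families of groups and proceeds by bounding Selmer groups, see for instance \cite{SW}. To pass from a finite $p^\infty$-Selmer group to \eqref{eq:goal}, one needs a converse theorem over $F$. At ordinary primes there is such a theorem, due to Wan \cite{Wan}. We know of none at supersingular primes over general totally real fields; the converse at every prime announced in \cite{OA} (see also \cite{BT}) is for curves over $\Q$. Our argument works directly with $L$-values and uses no converse theorem or main conjecture.

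\subsection{Non-vanishing of $L$-functions}
Motivated by conjectures of David, Fearnley and Kisilevsky \cite{DFK}, Fearnley, Kisilevsky and Kuwata \cite{FKK} used congruences between modular symbols to produce non-vanishing twists of large prime order. Kriz and Nordentoft \cite{KN} developed this into a theory of horizontal $p$-adic $L$-functions, on which \cite{FN} is based. These are measures on abelian Galois groups, and they only see Dirichlet twists. For non-abelian $G$, the function $L(f/F,s)$ involves twists of $f$ by Artin representations of higher dimension. We prove the following.

\begin{theorem}\label{thm:nonvan}
Let $f_1,\dots,f_n$ be newforms of weight $2$ and trivial character with $L(f_i,1)\neq0$ for all $i$. Let $G$ be a non-trivial finite group such that every prime factor of $|G|$ is good for $f_1,\dots,f_n$ (Definition \ref{def:good}; all but finitely many primes are good). Then there are infinitely many $G$-extensions $F/\Q$ with
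\[
L(f_1/F,1)\cdots L(f_n/F,1)\neq0 .
\]
If $G$ is nilpotent, the number of these in $\mathcal{F}_G(X)$ is $\gg X^{a(G)}(\log X)^{-\kappa}$ for some $\kappa<1$.
\end{theorem}

\begin{remark}
For abelian $G$, the results of \cite{FN} also allow higher even weight and non-trivial nebentypus. We do not treat these cases.
\end{remark}

\subsection{Proof strategy}
By induction on $|G|$, we have to pass from a totally real field $K$ with $L(f/K,1)\neq0$ to an extension with a prescribed $p$-group $\Pi$. Abelian measures do not suffice for this step. They need a non-vanishing value to start from, and the solutions of a non-split central embedding problem have no natural base point.

We instead fix an auxiliary CM extension $E/K$ and an anticyclotomic $\Z_p$-extension of $E$. Let $L/K$ be a Galois $p$-extension with group $\Gamma$ and suitably restricted ramification. To each intermediate field $F$ we attach a $p$-adic $L$-function $\cL_F\in\Oo[[t]]$ whose constant term is a non-zero multiple of $L(f/EF,1)$. Let $s_j(F)$ be the sum of the $j$th powers of its zeroes. This quantity does not depend on any choice of periods. Our key result, Theorem \ref{thm:measure}, states that there are \emph{integral} measures $\mu_j$ on $\Gamma$ with
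\begin{equation}\label{eq:intro}
s_j(L^H)=\sum_{g\in\Gamma}\mu_j(g)\,(\Ind_H^\Gamma 1)(g)\qquad\text{for all }H\leq\Gamma .
\end{equation}
These measures replace the horizontal $p$-adic $L$-function. For a large $\Gamma$, an argument of Chevalley--Warning type then yields a $\Pi$-extension $F\subset L$ such that $s_j(F)$ is $p$-adically very close to $|\Pi|s_j(K)$. The zeroes of $\cL_F$ are then close to those of $\cL_K$, and so $\cL_F(0)\neq0$.

The congruences behind \eqref{eq:intro} come from counting $\Gamma$-orbits in a toric period, but they are only useful if $\cL_F$ has vanishing $\mu$-invariant. Over $K$ this follows from the equidistribution of CM points. To carry it up to $L$, we show that the primitive quaternionic eigenform over $L$ restricts, modulo $p$, to a power of the one over $K$ (Theorem \ref{thm:restrict}).

Several ideas here are borrowed. Restriction to fixed points as a form of base change is the Smith theory of Treumann and Venkatesh \cite{TV}. Congruences obtained from orbit counting, and their linearization by a logarithm, are modelled on the work of Ritter--Weiss \cite{RW} and Kakde \cite{Kakde} on zeta functions. The ascent of $\mu=0$ is a Kida formula; for modular forms over abelian fields see \cite{PW}. Passing to a large group and then choosing a good quotient is reminiscent of Shafarevich's shrinking procedure \cite[\S9.6]{NSW}.

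\section{Good primes and admissible extensions}

\subsection{Definitions and first properties}
Let $f_1,\dots,f_n$ be newforms of weight $2$, trivial character and levels $N_i$.

\begin{definition}\label{def:good}
A prime $p\geq5$ not dividing $N_1\cdots N_n$ is \emph{good} if one can choose a prime $\mathfrak{p}_i\mid p$ in the Hecke field of each $f_i$, with residual representation $\rb_i$, such that:
\begin{enumerate}[\rm(G1)]
\item $a_p(f_i)$ is zero or a $\mathfrak{p}_i$-adic unit;
\item $\rb_i$ is absolutely irreducible on $G_{\Q(\mu_p)}$;
\item $H^2(\Q_\ell,\ad^0\rb_i)=0$ for all $\ell\mid N_i$;
\item there is $g\in G_{\Q(\mu_p)}$ with $\tr\rb_i(g)\neq\pm2$ for all $i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
All sufficiently large primes are good.
\end{lemma}
\begin{proof}
Suppose $p\geq5$ is unramified in the Hecke field. If $a_p(f_i)$ lies in every prime above $p$, then $a_p(f_i)/p$ is an algebraic integer all of whose conjugates have absolute value less than $1$, so it is zero. This gives (G1). The other conditions hold for large $p$ and any choice of the $\mathfrak{p}_i$. For (G3) see \cite[\S\S3, 5]{Weston}.

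Let $D_i$ be the derived subgroup of the image of $\rb_i$. It lies in $\rb_i(G_{\Q(\mu_p)})$. By \cite[\S2.3]{FN}, the proportion of unipotent elements in $D_i$ is $O(1/p)$, and $D_i\supset\SL_2(\F_p)$ unless $f_i$ has CM. In the CM case $D_i$ is diagonal and non-scalar, and some element of $G_{\Q(\mu_p)}$ swaps its eigenlines. This gives (G2). If an element of $D_i$ has trace $-2$, then its $p$th power is $-1$, so in $D_i$ there are at most as many elements of trace $-2$ as of trace $2$. The derived subgroup of the image of $\bigoplus\rb_i$ surjects onto each $D_i$, and (G4) follows by a union bound.
\end{proof}

Until Section \ref{sec:recurrence} we work with a single form $f$ of level $N$ and a good prime $p$. We fix an isomorphism $\mathbb{C}\cong\overline{\Q}_p$ inducing the chosen prime. Let $\Oo$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.

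\begin{definition}
A totally real field $K$ is \emph{admissible} if it has even degree, is obtained from $\Q$ by successive cyclic extensions, and is totally split at all primes dividing $Np$. An \emph{admissible pair} $(K,E)$ consists of such a field and a totally imaginary quadratic extension $E/K$ which is split above $Np$ and ramified at some finite prime. A finite Galois $p$-extension $L/K$ is \emph{admissible for $(K,E)$} if
\begin{enumerate}[\rm(1)]
\item it is totally split above $Np$, and
\item every prime $v$ ramified in $L/K$ is inert in $E$, and $\rb(\Frob_v)$ has distinct eigenvalues.
\end{enumerate}
\end{definition}

Local degrees in $L/K$ are powers of $p$. Hence, if $K\subset F\subset F'\subset L$ with $F'/F$ Galois, then $(F,EF)$ is an admissible pair and $F'/F$ is admissible for it. The field cut out by $\rb$ is ramified only at $Np$, so it is linearly disjoint from every admissible $K$. In particular, $\rb$ is absolutely irreducible on $G_{K(\mu_p)}$, and the base change $f_K$ is cuspidal of level $N$.

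\subsection{Embedding problems}
We need a variant of a theorem of Neukirch \cite{Neu} in which the ramified primes have a prescribed Frobenius. The proof follows his.

In this subsection, $K/\Q$ is a totally real Galois extension with group $U$, and $\Omega/\Q$ is a finite Galois extension containing $K(\mu_p)$. We assume that $\Gal(\Omega/K(\mu_p))$ has no composition factor of order $p$, so that $\Omega$ is linearly disjoint from every Galois $p$-extension of $K(\mu_p)$. We fix $\theta\in\Gal(\Omega/K(\mu_p))$ and a finite set $S_0$ of primes containing those ramified in $\Omega$. A \emph{$\theta$-prime} is a prime outside $S_0$ with Frobenius conjugate to $\theta$.

\begin{lemma}\label{lem:twoprimes}
Let $A$ be a simple $\F_p[U]$-module, let $e\geq1$, and let $L/\Q$ be a finite Galois extension such that $L/K$ is a $p$-extension. Let $S\supset S_0$ be a finite set containing the primes ramified in $L$, and let $y_v\in H^1(\Q_v,A)$ for $v\in S$. Then there is $x\in H^1(\Q,A)$ restricting to $y_v$ for all $v\in S$ and unramified outside $S$, except at two $\theta$-primes. These split completely in $L(\mu_{p^e})$, and at each of them $x$ vanishes on some Frobenius element.
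\end{lemma}
\begin{proof}
Put $A'=\Hom(A,\mu_p)$, and fix $0\neq a\in A$ and a primitive $p$th root of unity $\zeta$. We construct distinct $\theta$-primes $\ell_1,\ell_2,\dots\notin S$, split in $L(\mu_{p^e})$, each with a Frobenius element $\sigma_j$ and an inertia element $\tau_j$ in the same decomposition group, where $\tau_j$ multiplies $\ell_j^{1/p}$ by $\zeta$. Along with them we construct classes $x_j$, unramified outside $S\cup\{\ell_j\}$, such that
\[
x_j|_{\Q_v}=\tfrac12y_v\ \ (v\in S),\qquad x_j(\tau_j)=a,\qquad x_i(\sigma_j)=x_j(\sigma_i)=-x_i(\sigma_i)\ \ (i<j).
\]
Since $A$ is finite, $x_i(\sigma_i)=x_j(\sigma_j)$ for some $i<j$, and then $x=x_i+x_j$ is as required.

At step $j$, the class $x_j$ is prescribed on $S'=S\cup\{\ell_1,\dots,\ell_{j-1}\}$. By Poitou--Tate duality, it exists provided that $z\mapsto\langle a,z(\sigma_j)\rangle$ equals a certain linear form on $Z=H^1(G_{\Q,S'},A')$, determined by the prescribed classes.

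Let $L'$ be the extension of $L$ cut out by $x_1,\dots,x_{j-1}$. It is totally real and Galois over $\Q$. Thus complex conjugation is central in $\Gal(L'(\mu_{p^e})/\Q)$, and it acts on $A'$ by $-1$. It follows that a non-zero $z\in Z$ stays non-zero on $G_{L'(\mu_{p^e})}$, and so maps this group onto the simple module $A'$. Consequently, every linear form on $Z$ is $\langle a,z(\sigma)\rangle$ for some $\sigma\in G_{L'(\mu_{p^e})}$.

Next, $(x_1,\dots,x_{j-1})$ maps $G_{L(\mu_{p^e})}$ onto $A^{j-1}$, since the image is a submodule containing the images of the $\tau_i$. So some $\sigma\in G_{L(\mu_{p^e})}$ has both the required values $x_i(\sigma)$ and the required linear form. These conditions involve only a $p$-extension of $K(\mu_p)$, so we may also ask that $\sigma|_\Omega=\theta$. The Chebotarev density theorem provides $\ell_j$.
\end{proof}

\begin{proposition}\label{prop:embed}
Let $\Gamma$ be a finite $p$-group with an action of $U$. Then $G_\Q\to U$ lifts to a surjection $G_\Q\to\Gamma\rtimes U$ cutting out a field $L$ such that $L/K$ is totally split above $S_0$ and ramified only above $\theta$-primes.
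\end{proposition}
\begin{proof}
Fix $e\geq1$ such that $p^e$ kills $\Gamma$. We show by induction on $|\Gamma|$ that there is a surjective lift $\psi$ with two properties:
\begin{enumerate}[\rm(a)]
\item for $v\in S_0$, the group $\psi(G_{\Q_v})$ is conjugate to a subgroup of $U$;
\item every ramified prime outside $S_0$ is a $\theta$-prime, is $\equiv1\bmod p^e$, and has a Frobenius element in $\ker\psi$.
\end{enumerate}
Let $A\subset\Gamma$ be a minimal normal subgroup of $\Gamma\rtimes U$. It is a simple $\F_p[U]$-module. Let $\psi$ be a solution for $\Gamma/A$. At every place, $\psi$ has a local lift to $\Gamma\rtimes U$: on $S_0$ one satisfying (a), at the other unramified primes an unramified one, and at the primes in (b) one killing the given Frobenius element. The last exists because $\ell\equiv1\bmod p^e$. As in the previous proof, $H^1(\Q,A')$ injects into $\Hom(G_{K(\mu_p)},A')$. Hence $\Sha^1(\Q,A')=0$ and, dually, $\Sha^2(\Q,A)=0$. So $\psi$ has a global lift $\psi'$.

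Let $S$ consist of $S_0$, the primes ramified in $\psi'$, and one further prime $v_0$ that splits completely in the field cut out by $\psi$. At $v_0$, take as local lift an unramified homomorphism with non-trivial image in $A$. Let $y_v$ be the class of the cocycle which turns $\psi'$ into the chosen local lift at $v\in S$. Apply Lemma \ref{lem:twoprimes} to the field cut out by $\psi'$. The twist of $\psi'$ by $x$ satisfies (a) and (b). Its image meets $A$ in a non-zero submodule, so it is surjective.
\end{proof}

\section{Quaternionic forms in $p$-extensions}

\subsection{Forms and deformation rings}
Let $(K,E)$ be an admissible pair. Let $B/K$ be the quaternion algebra ramified exactly at the infinite places, and let $\bG=PB^\times$. We write $\widehat{F}$ for the finite adeles of a number field $F$. Identifications $B_v\cong M_2(K_v)$ will be specified in Section \ref{sec:padic}; over extensions of $K$ we use their base changes.

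Let $L/K$ be admissible with group $\Gamma$ of order $q$, and let $Q$ be the set of primes ramified in $L/K$. Each $v\in Q$ has norm $Nv\equiv1\bmod p$. For $F=K$ or $L$ we use three levels
\[
U_F\supset U_{F,0}(Q)\supset U_F(Q)
\]
in $\bG(\widehat F)$. The first is $\Gamma_0(N)$-level. The second has, in addition, Iwahori level at the primes $w$ above $Q$. The third further requires the ratio of the diagonal entries to have order prime to $p$ modulo each such $w$. At each level, the group for $L$ is $\Gamma$-stable and meets $\bG(\widehat K)$ in the group for $K$.

For a level $U$, put $X_F(U)=\bG(F)\backslash\bG(\widehat F)/U$. Since $p\geq5$ is unramified in $F$, the group $\bG(F)$ has no element of order $p$. This has two consequences. First, the $p$-group $\Delta=U_{K,0}(Q)/U_K(Q)$ acts freely on $X_K(U_K(Q))$. Second,
\begin{equation}\label{eq:inj}
X_K(U_K(Q))\longrightarrow X_L(U_L(Q))^\Gamma\quad\text{is injective.}
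\end{equation}
Indeed, if $g_1,g_2$ have the same image, then $\{b\in\bG(L):bg_1\in g_2U_L(Q)\}$ is a finite $\Gamma$-set of order prime to $p$, so it has a fixed point.

Let $S_F$ and $S_F(Q)$ be the modules of $\Oo$-valued functions on $X_F(U_F)$ and $X_F(U_F(Q))$. They carry Hecke operators $T_w$ at the primes away from $p$ and the level, and a subscript $\m$ denotes localization at $\rb$. Write $a_w$ for the eigenvalues of $f_F$. By the Jacquet--Langlands correspondence, these occur in $S_F$ on a line. Let $\Phi_F$ be a generator, so that $\Phi_F\not\equiv0\bmod\varpi$. The line is defined over a real field, so $\Gamma$ acts on $\Phi_L$ through $\{\pm1\}$. Hence $\Phi_L$ is $\Gamma$-invariant.

Let $R_F(Q)$ be the universal ring for deformations of $\rb|_{G_F}$ which have cyclotomic determinant, are unramified away from $Np$ and $Q$, and are finite flat above $p$. It acts on $S_F(Q)_\m$, with the trace of $\Frob_w$ acting as $T_w$. Let $I_F(Q)$ be the kernel of the map $R_F(Q)\to\Oo$ given by $f_F$. Define $R_K$ and $I_K$ in the same way without $Q$. We use the Taylor--Wiles theorem only in the minimal case.

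\begin{theorem}[\cite{TW,Diamond,Fujiwara}; see also \cite{Manning}]\label{thm:TW}
The ring $R_K$ is a finite flat complete intersection over $\Oo$, and $(S_K)_\m$ is a non-zero free $R_K$-module.
\end{theorem}

The hypotheses of that theorem hold here. The representation $\rb$ is absolutely irreducible on $G_{K(\mu_p)}$. The local framed deformation rings are formally smooth: above $p$ because $K_v=\Q_p$, and above $N$ by (G3), where they coincide with the minimally ramified rings.

\subsection{Equivariant presentations}
Choose a finite set $V$ of primes of $K$, prime to $Np$ and totally split in $L$. Let $V_L$ be the set of primes above them, on which $\Gamma$ acts freely. Put $\mathcal{B}=\Oo[[X_w:w\in V_L]]$, with maximal ideal $\n$. The ring $R_L(Q)$ is generated by traces of the universal deformation $\rho$. So for $V$ large, Chebotarev gives a $\Gamma$-equivariant surjection
\[
\mathcal{B}\to R_L(Q),\qquad X_w\mapsto\tr\rho(\Frob_w)-a_w .
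\]
Let $J$ be its kernel. Enlarging $V$, we may assume that the $T_w-a_w$ with $w\in V_L$ cut out $\m$ in $S_L(Q)$. Likewise, we may assume that the $T_v-a_v$ with $v\in V$ cut out $\m$ in $S_K(Q)$; this is possible because $\Gamma$ has no non-trivial characters in characteristic $p$. Let $\diag\colon\mathcal{B}\to\Oo[[X_v:v\in V]]$ send $X_w$ to $X_v$ for $w\mid v$.

\begin{lemma}\label{lem:present}
The ideal $J$ has generators $(h_w)_{w\in V_L}$ with $\gamma h_w=h_{\gamma w}$ for all $\gamma\in\Gamma$. Moreover, $R_K(Q)=\Oo[[X_v:v\in V]]/\diag(J)$.
\end{lemma}
\begin{proof}
Write $R=R_L(Q)$. The group $G_K$ acts on $R$ through $\Gamma$, with $g(\tr\rho(h))=\tr\rho(ghg^{-1})$. By Schur's lemma, and since $p$ is odd, each $g\in G_K$ determines a unique $r(g)\in\GL_2(R)$ which lifts $\rb(g)$, has cyclotomic determinant, and satisfies
\[
\rho(ghg^{-1})=r(g)\,g(\rho(h))\,r(g)^{-1}\qquad(h\in G_L).
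\]
Uniqueness shows that $r$ extends $\rho$ and is a cocycle: $r(gg')=r(g)\,g(r(g'))$. Over the coinvariant ring $R_\Gamma=R/(\gamma x-x)$ it becomes a representation. It is flat above $p$, since those decomposition groups lie in $G_L$. The resulting map $R_K(Q)\to R_\Gamma$ is inverse to the one given by restriction. This proves the second assertion.

For the first assertion, by Nakayama's lemma over $\mathcal B$ and over the local ring $k[\Gamma]$, it suffices to show that
\begin{equation}\label{eq:relations}
\dim_k\Hom_\Gamma(J/\n J,k)\leq|V|.
\end{equation}
Let $\Sigma$ be the set of places of $K$ above $Np\infty$ or in $Q$. Let $H^i_{\rm fl}$ be the cohomology of
\[
\operatorname{Cone}\Big(C^\bullet(G_{K,\Sigma},\ad^0\rb)\to\bigoplus_{v\mid p}C^\bullet(K_v,\ad^0\rb)/C^\bullet_{v,\rm fl}\Big)[-1],
\]
where $C^\bullet_{v,\rm fl}$ consists of all $0$-cochains and the flat $1$-cocycles, as in \cite[\S2.2]{CHT}. The tangent space of $R_K(Q)$ is $H^1_{\rm fl}$. The global complex has Euler characteristic $-2[K:\Q]$, and each of the $[K:\Q]$ local quotients has Euler characteristic $-2$. Irreducibility on $G_{K(\mu_p)}$ gives $H^0_{\rm fl}=H^3_{\rm fl}=0$. Hence $\dim H^1_{\rm fl}=\dim H^2_{\rm fl}$.

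An element $u\in\Hom_\Gamma(J/\n J,k)$ defines by pushout a $\Gamma$-equivariant extension $0\to k\to R_u\to R\to0$. Lift $r$ to a continuous map $r'\colon G_{K,\Sigma}\to\GL_2(R_u)$ with cyclotomic determinant. For each $v\mid p$, lift $r|_{G_{K_v}}$ to a flat representation with cyclotomic determinant, which is possible by formal smoothness. The $2$-cocycle $r'(g)\,g(r'(g'))\,r'(gg')^{-1}$, together with the differences between $r'$ and the local lifts, defines a class in $H^2_{\rm fl}$. This class depends linearly on $u$.

Suppose the class vanishes. Then $r'$ can be chosen to be a cocycle which is flat on one decomposition group above each $v\mid p$. The cocycle relation makes it flat on all of them. Its restriction to $G_L$ gives a section $s\colon R\to R_u$, which is $\Gamma$-equivariant, as one checks on traces. Then $X_w\mapsto X_w-s(X_w)\in k$ is a $\Gamma$-invariant linear form on $\n/(\n^2,\varpi)$ whose restriction to $J$ is $u$. The invariant forms make up a space of dimension $|V|$, and those vanishing on $J$ form the tangent space of $R_\Gamma=R_K(Q)$. So the left side of \eqref{eq:relations} is at most $|V|-\dim H^1_{\rm fl}+\dim H^2_{\rm fl}=|V|$.
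\end{proof}

\subsection{Restriction to the base field}

\begin{theorem}\label{thm:restrict}
There is $u\in\Oo^\times$ such that $\Phi_L(g)\equiv u\,\Phi_K(g)^q\bmod\varpi$ for all $g\in\bG(\widehat K)$.
\end{theorem}
\begin{proof}
\emph{Step 1: two determinants.} Write $h_w=\sum_{w'}c_{ww'}X_{w'}$ with $\gamma c_{ww'}=c_{\gamma w,\gamma w'}$, which is possible because $\Gamma$ acts freely on $V_L$. For $w\mid v$ put $b_{vv'}=\sum_{w'\mid v'}\diag(c_{ww'})$. Then the elements $\sum_{v'}b_{vv'}X_{v'}$ are defining relations for $R_K(Q)$. Set
\[
\Theta_L=\det(c_{ww'})\in\mathcal{B}^\Gamma,\qquad\Theta_K=\det(b_{vv'}).
\]
By Cramer's rule, $\Theta_F$ annihilates $I_F(Q)$. The matrix $(\diag c_{ww'})$ is given by a matrix over the group ring of $\Gamma$, with augmentation $(b_{vv'})$. Filtering $k[\Gamma]$ by two-sided ideals with one-dimensional quotients gives
\begin{equation}\label{eq:diag}
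\diag(\Theta_L)\equiv\Theta_K^q\bmod\varpi .
\end{equation}
We let $\Theta_F$ act on $S_F(Q)_\m$ through $R_F(Q)$, and by zero on the other local summands of $S_F(Q)$. As it annihilates $I_F(Q)$, it acts as $\Theta_F(0)e_f$. Here $e_f$ is the projector onto the $f_F$-isotypic part of $S_F(Q)[1/p]$.

\emph{Step 2: $\Phi_K\in\Theta_KS_K(Q)$.} By Theorem \ref{thm:TW} and Tate's theorem \cite[Proposition 2.1]{DRS}, the annihilator of $I_K$ in $R_K$ has a generator $\Theta_0$ whose image $\Theta_0(0)\in\Oo$ has valuation $\operatorname{length}(I_K/I_K^2)$. By freeness, $\Phi_K=\Theta_0\delta_0$ for some $\delta_0\in(S_K)_\m$. Since $\Delta$ acts freely, $\delta_0=\sum_{d\in\Delta}d\delta$ for some $\delta\in S_K(Q)$. The group $\Delta$ acts trivially on the $f_K$-isotypic part, so
\begin{equation}\label{eq:unit}
\Theta_K\delta=\frac{\Theta_K(0)}{|\Delta|\,\Theta_0(0)}\,\Phi_K .
\end{equation}
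At $v\in Q$ the residual Frobenius eigenvalues are distinct. So, as in \cite{TW}, the action of inertia makes $R_K(Q)$ an $\Oo[\Delta]$-algebra whose quotient by the augmentation ideal is $R_K$. We obtain an exact sequence
\[
\Delta\otimes\Oo\to I_K(Q)/I_K(Q)^2\to I_K/I_K^2\to0 .
\]
The length of the middle term is the valuation of $\Theta_K(0)$. Hence the scalar in \eqref{eq:unit} has valuation at most $0$. As $\Phi_K$ is primitive, the scalar is a unit, and we rescale $\delta$ so that $\Theta_K\delta=\Phi_K$.

\emph{Step 3: restriction of Hecke operators.} We now work modulo $\varpi$, and write $\varphi|$ for the restriction of a function to $\bG(\widehat K)$. Let $h\in k[X_w:w\in V_L]$ be $\Gamma$-invariant with $\diag(h)=\beta^q$, and let $\varphi\in S_L(Q)/\varpi$ be $\Gamma$-invariant with $\varphi|=\psi^q$. We claim that
\begin{equation}\label{eq:brauer}
(h\varphi)|=(\beta\psi)^q .
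\end{equation}
Expand $h$ in monomials in the $T_w=X_w+a_w$. A non-trivial $\Gamma$-orbit of monomials has size divisible by $p$, so it contributes zero both to $\diag(h)$ and to $(h\varphi)|$. The invariant monomials are products of the operators $\prod_{w\mid v}T_w$. Such an operator sums over tuples of neighbours indexed by $w\mid v$. At a point of $\bG(\widehat K)$, the group $\Gamma$ permutes these tuples without changing the summands, and only the diagonal tuples survive. Thus $(\prod_{w\mid v}T_w\varphi)|=T_v(\psi^q)=(T_v\psi)^q$, and \eqref{eq:brauer} follows.

For $M$ sufficiently divisible, the operator $\Theta_L$ is given modulo $\varpi$ by the invariant polynomial $h=\Theta_L^{<qM}\prod_w(1-X_w^M)$. The superscript denotes truncation by total degree. By \eqref{eq:diag}, we have $\diag(h)=\beta^q$, where $\beta=\Theta_K^{<M}\prod_v(1-X_v^M)$ gives the operator $\Theta_K$. Using \eqref{eq:inj}, extend $\delta^q$ by zero to a $\Gamma$-invariant function $\delta_L\in S_L(Q)$. Then $\Psi=\Theta_L\delta_L$ is $\Gamma$-invariant and $f_L$-isotypic, and $\Psi|\equiv\Phi_K^q$.

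\emph{Step 4: removing the level at $Q$.} Since $f_L$ is unramified above $Q$, the form $\Psi$ is $U_{L,0}(Q)$-invariant. Its trace to level $U_L$ equals $c\,\Phi_L$ for some $c\in\Oo$. The $\Gamma$-fixed points of $U_L/U_{L,0}(Q)$, a product of projective lines over residue fields, are $U_K/U_{K,0}(Q)$. Therefore
\[
c\,\Phi_L|\equiv\prod_{v\in Q}(Nv+1)\,\Phi_K^q\equiv2^{|Q|}\Phi_K^q\bmod\varpi .
\]
The right side is non-zero, so $c$ is a unit.
\end{proof}

\section{Anticyclotomic $p$-adic $L$-functions}\label{sec:padic}

We keep $(K,E)$ and $L$, and let $F$ denote any intermediate field of $L/K$. Embed $E$ in $B$, and let $\bT\subset\bG$ be the torus $E^\times/K^\times$. We choose the identifications $B_v\cong M_2(K_v)$ so that $\Oo_{E,v}\subset M_2(\Oo_{K,v})$ for all $v$, and so that $\bT$ is the diagonal torus for $v\mid Np$. Fix a prime $P\mid p$ of $K$.

\subsection{Local vectors}
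We first treat ordinary and supersingular primes on the same footing. The supersingular construction is a local version of those of Pollack \cite{Pollack} and Darmon--Iovita \cite{DI}.

Let $\mathcal{M}$ be the free $\Oo$-module on the vertices of the tree of $\PGL_2(\Q_p)$, modulo the image of $T_p-a_p$. It is torsion-free, because $T_p-a_p$ is injective modulo $\varpi$. Let $x_0$ be the standard vertex, and put $x_n=\left(\begin{smallmatrix}p^n&1\\0&1\end{smallmatrix}\right)x_0$. Let $u\in\Q_p^\times$ act as $\left(\begin{smallmatrix}u&0\\0&1\end{smallmatrix}\right)$. For $n\geq1$, the vertex $x_n$ lies at distance $n$ from the standard apartment, and its stabilizer in $\Z_p^\times$ is $1+p^n\Z_p$.

Write $\Oo[[1+p\Z_p]]=\Oo[[s]]$ with $s=[1+p]-1$, and extend $[\,\cdot\,]$ to $\Z_p^\times$ trivially on $\mu_{p-1}$. Put $\omega_n=(1+s)^{p^{n-1}}-1$ and
\[
y_n=\sum_{u\in(\Z/p^n)^\times}[u]\,ux_n,\qquad y_n'=\sum_{u\in(\Z/p^n)^\times}[u]\,ux_{n-1}\qquad\text{in }\mathcal{M}[s]/(\omega_n).
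\]
For even $n\geq2$ we define a divisor $\eta_n$ of $\omega_n$ and a vector $z_n\in\mathcal{M}[s]/(\eta_n)$ as follows.
\begin{itemize}
\item If $a_p$ is a unit, let $\alpha$ be the unit root of $X^2-a_pX+p$. Put $\eta_n=\omega_n$ and $z_n=\alpha^{-n}(y_n-\alpha^{-1}y_n')$.
\item If $a_p=0$, let $\nu_n$ be the product of the $-\omega_j/\omega_{j-1}$ over odd $j$ with $3\leq j<n$. Put $\eta_n=\omega_n/\nu_n$ and $z_n=y_n/\nu_n$.
\end{itemize}

\begin{lemma}\label{lem:local}
The $z_n$ are well defined, $z_{n+2}\equiv z_n\bmod\eta_n$, and $[u]\,uz_n=z_n$ for $u\in\Z_p^\times$. In the $\Q_p^\times$-coinvariants of $\mathcal{M}$, the value of $z_n$ at $s=0$ is $x_0$ times a non-zero constant.
\end{lemma}
\begin{proof}
For $n\geq1$, the translates of $x_{n+1}$ under $(1+p^n\Z_p)/(1+p^{n+1}\Z_p)$ sum to $a_px_n-x_{n-1}$. In the coinvariants we have $(p-1)x_1=(a_p-2)x_0$. In the ordinary case these relations give the compatibility, and the constant is $(1-\alpha^{-1})^2$. It is non-zero because $|\alpha|=\sqrt p$.

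Suppose $a_p=0$, and let $\chi$ be a character of $\Z_p^\times/\mu_{p-1}$ of conductor $p^j$. For $n\geq3$, the first relation gives $y_n(\chi)=0$ if $j=n-1$, and $y_n(\chi)=-p\,y_{n-2}(\chi)$ if $j\leq n-2$. So for even $n$, the element $y_n$ vanishes at the roots of $\nu_n$. As $\mathcal{M}$ is torsion-free, $y_n$ is divisible by $\nu_n$. Compatibility and equivariance can be checked at the roots of $\eta_n$, where $\omega_{n+1}/\omega_n$ takes the value $p$. The constant is $1-p$, since $y_2=(1-p)x_0$ at $s=0$.
\end{proof}

\subsection{Construction and interpolation}
Let $W_F$ be the maximal compact subgroup of $\bT(\widehat F)$, and let $C_F=\bT(F)\backslash\bT(\widehat F)/W_F$, a finite group. The finite group $\bT(F)\cap W_F$ has order prime to $p$. Let $W_K^P$ be the part of $W_K$ away from $P$, and put $C_\infty=\bT(K)\backslash\bT(\widehat K)/W_K^P$. The image of $\Z_p^\times\subset\bT(K_P)$ is open in $C_\infty$, so the quotient $\mathcal{G}$ of $C_\infty$ by its torsion subgroup is isomorphic to $\Z_p$. Put
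\[
\Lambda=\Oo[[\mathcal{G}]]=\Oo[[t]]\supset\Oo[[s]].
\]
Let $\xi\colon\bT(\widehat K)\to\Lambda^\times$ be the tautological character, and let $\xi_F=\xi\circ N_{F/K}$.

For each prime $v$ ramified in $E/K$, fix a uniformizer of $E_v$, and let $\pi_w$ be its image in $\bT(F_w)$ for $w\mid v$. Such $v$ are unramified in $L$. Hence the function $\Phi_F'=\prod_w(1+\pi_w)\Phi_F$, where $\pi_w$ acts by right translation, is $W_F$-invariant.

Right translation also defines a map from $\bigotimes_{w\mid P}\mathcal{M}$ to functions on $\bG(\widehat F)$, sending $\otimes x_0$ to $\Phi'_F$. By Lemma \ref{lem:local}, there is a unique $\cP_F\in\Lambda$ such that
\begin{equation}\label{eq:period}
\cP_F\equiv\sum_{c\in C_F}\xi_F(c)\Big(\big(\textstyle\bigotimes_{w\mid P}z_n\big)\Phi_F'\Big)(c)\bmod\eta_n\qquad\text{for all even }n\geq2 .
\end{equation}
Let $\iota$ be the involution of $\Lambda$ given by inversion on $\mathcal{G}$, and put $\cL_F=\cP_F\cP_F^\iota$.

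\begin{proposition}\label{prop:interp}
Let $\chi$ be a character of $\mathcal{G}$ which kills some $\eta_n$. Then
\[
\cL_F(\chi)=c_F\,e(\chi)^{[F:K]}\,L(f/EF,\chi\circ N_{EF/E},1),
\]
where $c_F\neq0$ does not depend on $\chi$, the factor $e(\chi)$ does not depend on $F$, and $e(1)\neq0$.
\end{proposition}
\begin{proof}
Up to a volume, $\cP_F(\chi)$ is the toric period of a pure tensor. By Waldspurger's formula (\cite{Wald}, \cite[Theorem 1.4]{YZZ}), $\cP_F(\chi)\cP_F(\chi^{-1})$ is the product of a non-zero constant, the $L$-value, and normalized local toric integrals. At a non-split place, the character is trivial and the vector is a non-zero real $\bT(F_w)$-invariant vector. At a split place $w\nmid P$, the character is unramified and the vector is a newvector, whose zeta integral is the local $L$-factor. In both cases the normalized integral is non-zero and independent of $\chi$. At each of the $[F:K]$ places $w\mid P$, the local data are those at $P$, and we call the integral $e(\chi)$. Lemma \ref{lem:local} shows that $e(1)\neq0$.
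\end{proof}

\subsection{The $\mu$-invariant over the base}
The following argument is that of Vatsal \cite{Vatsal}. For a level $U$ whose reduced norms are the units of $\widehat K$, the reduced norm maps $X_K(U)$ onto the narrow class group of $K$ modulo squares. Call the fibres \emph{components}. We use the following equidistribution theorem.

\begin{theorem}[{\cite[Corollary 2.10]{CV}}]\label{thm:CV}
Let $\tau_1,\dots,\tau_m\in\bT(\widehat K)$ be pairwise distinct modulo the subgroup generated by $\bT(K)$ and the elements with trivial $P$-component. For $g\in\bG(K_P)$ outside finitely many double cosets $\bT(K_P)gU_P$, the set $\{(c\tau_ig)_i:c\in\bT(\widehat K)\}\subset X_K(U)^m$ is a union of products of components.
\end{theorem}

\begin{proposition}\label{prop:mu}
We have $\cP_K\not\equiv0\bmod\varpi$.
\end{proposition}
\begin{proof}
Since $\rb$ is irreducible, a non-zero $k$-valued form with almost all eigenvalues equal to $a_v$ cannot factor through the reduced norm. By strong approximation, it cannot be invariant under any $\SL_2(K_v)$. If such a form is spherical at $v$ and killed by $1+\pi_v$, then it is invariant under the stabilizers of two adjacent vertices, and hence under $\SL_2(K_v)$. Applying this one prime at a time shows that $\Phi'_K\not\equiv0\bmod\varpi$.

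Suppose that $\cP_K\equiv0$. Let $\tau_1,\dots,\tau_m$ represent the torsion subgroup of $C_\infty$. An element with trivial $P$-component which is torsion in $C_\infty$ has a power in $W_K^P$, and so lies in $W_K^P$. Thus Theorem \ref{thm:CV} applies to the $\tau_i$.

Consider the sum \eqref{eq:period} for $F=K$ with $y_n$ in place of $z_n$, as an element of the group ring $\Lambda/(\omega_n)$. Up to a unit, the coefficient of $\xi(c)$ is $\sum_i\Phi_K'(c\tau_ix_n)$. If $a_p=0$, this sum equals $\nu_n\cP_K\equiv0$. In the ordinary case, it is congruent to $\alpha^{-1}$ times the corresponding sum for $y_n'$. In both cases its coefficients modulo $\varpi$ are invariant under $\kappa_n=1+p^{n-1}\in\bT(K_P)$.

Fix vertices $x,x'$ at distance $2$ in the tree at $P$, and put $\Psi(g)=\Phi'_K(gx)-\Phi'_K(gx')$. Choose $g_n\in\bG(K_P)$ carrying $(x,x')$ to $(x_n,\kappa_nx_n)$. We have shown that
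\[
\sum_i\Psi(c\tau_ig_n)\equiv0\bmod\varpi\qquad\text{for all }c\in\bT(\widehat K)\text{ and all even }n.
\]
Take $n$ large. By Theorem \ref{thm:CV}, the first argument can move freely within its component while the others stay fixed. Every component occurs, by class field theory, because $E/K$ is ramified at a finite prime. So $\Psi$ modulo $\varpi$ factors through the reduced norm, and is therefore zero. This makes $\Phi'_K$ modulo $\varpi$ invariant under $\SL_2(K_P)$, a contradiction.
\end{proof}

\subsection{Congruences in $p$-extensions}

\begin{lemma}\label{lem:class}
Let $K\subset F\subset F'\subset L$ with $F'/F$ Galois of group $H$. Then $C_F\to C_{F'}^H$ is bijective.
\end{lemma}
\begin{proof}
The group $D_{F'}=\bT(\widehat{F'})/W_{F'}$ is free abelian on the primes of $F'$ that split in $EF'$. These lie above primes that split in $EF/F$, which are unramified in $F'$ by admissibility. Hence $D_{F'}^H=D_F$. We have an exact sequence $\bT(F')\to D_{F'}\to C_{F'}\to1$ in which the first map has finite kernel of order prime to $p$. After inverting $2$, the module $\bT(F')$ is a direct summand of $(EF')^\times$. So $H^1(H,\bT(F'))=0$ by Hilbert's Theorem 90, and the lemma follows by taking $H$-invariants.
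\end{proof}

\begin{proposition}\label{prop:cong}
Let $K\subset F\subset F'\subset L$ with $F'/F$ Galois of degree $d$. Then
\begin{enumerate}[\rm(i)]
\item $\cP_{F'}\equiv u\,\cP_F^{\,d}\bmod\varpi$ for some $u\in\Oo^\times$;
\item $\partial_t\cP_{F'}\in d\Lambda$.
\end{enumerate}
Both statements also hold with $\cL$ in place of $\cP$.
\end{proposition}
\begin{proof}
Put $H=\Gal(F'/F)$. Lift $z_n$ to a finite sum $\sum_xb_x\,x$ of vertices with $b_x\in\Lambda$. Modulo $\eta_n$, the term of \eqref{eq:period} indexed by $c\in C_{F'}$ depends only on the $H$-orbit of $c$. If $c$ has stabilizer $H_1$, then by Lemma \ref{lem:class} we may represent it in $\bT(\widehat{F_1})$, where $F_1=(F')^{H_1}$. Its orbit contributes
\begin{equation}\label{eq:orbit}
[H:H_1]\,\xi_{F_1}(c)^{|H_1|}\sum_{\mathbf{x}=(x_w)_{w\mid P}}\Big(\prod_{w\mid P}b_{x_w}\Big)\Phi'_{F'}(c\,\mathbf{x}).
\end{equation}
The group $H_1$ permutes the tuples $\mathbf{x}$ without changing the summands. It acts freely on the primes $w\mid P$. So if $\mathbf{x}$ has stabilizer $H_2\leq H_1$, then $\prod_wb_{x_w}$ is an $|H_2|$th power in $\Lambda$. Thus $\cP_{F'}$ is congruent modulo $\eta_n$ to a sum of terms
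\[
a\,[H:H_2]\,y^{|H_2|},\qquad a\in\Oo,\ y\in\Lambda .
\]
The derivative of each such term is divisible by $d$. Since $\eta_n$ and $\partial_t\eta_n$ tend to $0$ and $d\Lambda$ is closed, (ii) follows.

Modulo $\varpi$ only the terms with $H_2=H$ survive. These are indexed by $c\in C_F$ and tuples of vertices over $F$. In the expansion of $\prod_w(1+\pi_w)$, the same orbit argument leaves only the $H$-stable sets of primes. So Theorem \ref{thm:restrict} for $F'/F$ gives $\Phi'_{F'}\equiv u\,(\Phi'_F)^d$ on $\bG(\widehat F)$. Each surviving term is therefore $u$ times the $d$th power of the corresponding term of $\cP_F$. This proves (i). Both properties are preserved by $\iota$ and by taking products.
\end{proof}

\section{Zeroes of $p$-adic $L$-functions}

\subsection{A non-commutative measure}
Every intermediate field $F$ of $L/K$ is reached from $K$ by successive Galois extensions. So Propositions \ref{prop:mu} and \ref{prop:cong}(i) show that $\cL_F$ is a unit times a distinguished polynomial $\mathcal{W}_F$, and that
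\begin{equation}\label{eq:kida}
\deg\mathcal{W}_F=[F:K]\deg\mathcal{W}_K .
\end{equation}
Let $s_j(F)\in\Oo$ be the sum of the $j$th powers of the roots of $\mathcal{W}_F$.

\begin{theorem}\label{thm:measure}
For each $j\geq1$ there is a function $\mu_j\colon\Gamma\to\Oo$ such that \eqref{eq:intro} holds.
\end{theorem}
\begin{proof}
In the $\varpi$-adic completion of $\Oo((t))$, the element $\cL_F$ is a unit, and the coefficient of $t^{-j-1}$ in $\partial_t\cL_F/\cL_F$ is $s_j(F)$. So Proposition \ref{prop:cong}(ii) gives
\begin{equation}\label{eq:div}
s_j(L^H)\in[H':H]\,\Oo\qquad\text{whenever }H\trianglelefteq H'\leq\Gamma .
\end{equation}
Suppose that $\sum_a\Ind_{H_a}^\Gamma1=\sum_b\Ind_{H'_b}^\Gamma1$. By Artin formalism and Proposition \ref{prop:interp}, the products $\prod_a\cL_{L^{H_a}}$ and $\prod_b\cL_{L^{H'_b}}$ agree at infinitely many characters, up to a fixed non-zero constant. They therefore have the same zeroes. Hence $\Ind_H^\Gamma1\mapsto s_j(L^H)$ extends to a $\Q$-linear map $\sigma_j$ on the span of the permutation characters.

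For a cyclic subgroup $C\leq\Gamma$ with normalizer $N(C)$, let $1_C$ be the indicator function of the conjugates of the generators of $C$. If $C$ is trivial, then $1_C=|\Gamma|^{-1}\Ind_C^\Gamma1$. Otherwise
\[
1_C=\frac{\Ind_C^\Gamma1}{[N(C):C]}-\frac{\Ind_{C^p}^\Gamma1}{[N(C):C^p]} .
\]
By \eqref{eq:div}, $\sigma_j(1_C)\in\Oo$ in both cases. Pick one $C$ in each conjugacy class, with a generator $g_C$. Every permutation character $\psi$ equals $\sum_C\psi(g_C)1_C$. So we may take $\mu_j(g_C)=\sigma_j(1_C)$, and $\mu_j=0$ elsewhere.
\end{proof}

\subsection{Recurrence}\label{sec:recurrence}
We use the following well-known variant of the Chevalley--Warning theorem.

\begin{lemma}\label{lem:CW}
Let $h_1,\dots,h_b\in\Z[\eps_1,\dots,\eps_r]$ have degree at most $D$ and no constant term. If $r>bDp^m$, then they have a common zero modulo $p^m$ in $\{0,1\}^r\setminus\{0\}$.
\end{lemma}
\begin{proof}
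The polynomial $h=\prod_i\binom{h_i-1}{p^m-1}$ has degree less than $r$, so its alternating sum over $\{0,1\}^r$ vanishes. By Lucas's theorem, $h(\eps)\equiv1\bmod p$ at the common zeroes modulo $p^m$, and $h(\eps)\equiv0\bmod p$ elsewhere. Hence $0$ is not the only common zero.
\end{proof}

Let $\Gamma$ and $\Pi$ be finite $p$-groups. An \emph{$r$-cube} is a family of homomorphisms $\phi_\eps\colon\Gamma\to\Pi$, indexed by $\eps\in\{0,1\}^r$, with the following property. For each $g\in\Gamma$ there are elements $\pi_1,\dots,\pi_l\in\Pi$ and indices $j_1,\dots,j_l$ such that
\[
\phi_\eps(g)=\pi_1^{\eps_{j_1}}\cdots\pi_l^{\eps_{j_l}}\qquad\text{for all }\eps .
\]

\begin{proposition}\label{prop:recur}
Let $p$ be good for $f_1,\dots,f_n$, and let $\Pi$ be a finite $p$-group. For each $i$, let $(K_i,E_i)$ be an admissible pair for $f_i$ with $L(f_i/E_i,1)\neq0$. Then there is $r\geq1$ with the following property. Let $L_i/K_i$ be admissible extensions whose Galois groups are identified with one group $\Gamma$, and let $(\phi_\eps)$ be an $r$-cube from $\Gamma$ to $\Pi$. Then there is $\eps\neq0$ such that
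\[
L\big(f_i/L_i^{\ker\phi_\eps},1\big)\neq0\qquad\text{for all }i.
\]
\end{proposition}
\begin{proof}
Fix $i$ and drop it from the notation. Put $F_\eps=L^{\ker\phi_\eps}$ and $\mathcal{W}_\eps=\mathcal{W}_{F_\eps}^{[\Pi:\phi_\eps(\Gamma)]}$. By \eqref{eq:kida}, all the $\mathcal{W}_\eps$ have the same degree $\lambda=|\Pi|\deg\mathcal{W}_K$. We have $\mathcal{W}_0=\mathcal{W}_K^{|\Pi|}$, so $\mathcal{W}_0(0)\neq0$ by Proposition \ref{prop:interp}.

Let $s_j(\eps)$ be the power sums of the roots of $\mathcal{W}_\eps$. By Newton's identities, $\lambda!\,\mathcal{W}_\eps(0)$ is a universal integral polynomial in $s_1(\eps),\dots,s_\lambda(\eps)$. So there is $m$, independent of $L$, such that $\mathcal{W}_\eps(0)\neq0$ whenever
\begin{equation}\label{eq:close}
s_j(\eps)\equiv s_j(0)\bmod p^m\qquad(1\leq j\leq\lambda).
\end{equation}
In that case $L(f/EF_\eps,1)\neq0$, and hence its factor $L(f/F_\eps,1)$ is non-zero.

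By Theorem \ref{thm:measure},
\[
s_j(\eps)=|\Pi|\sum_{g\in\ker\phi_\eps}\mu_j(g).
\]
The augmentation ideal of $(\Z/p^m)[\Pi]$ is nilpotent, say of index $D$. In this ring we have
\[
\phi_\eps(g)=\big(1+\eps_{j_1}(\pi_1-1)\big)\cdots\big(1+\eps_{j_l}(\pi_l-1)\big),
\]
which is a polynomial of degree less than $D$ in $\eps$. Its coefficient at the identity is the indicator of the condition $g\in\ker\phi_\eps$. Since $\mu_j$ is integral, $s_j(\eps)$ modulo $p^m$ is a polynomial of degree less than $D$ in $\eps$.

After choosing a $\Z_p$-basis of $\Oo$, the conditions \eqref{eq:close} for all $i$ become a system of polynomial congruences without constant terms. Their number, degrees and moduli are bounded independently of $r$, $\Gamma$ and the $L_i$. Lemma \ref{lem:CW} completes the proof.
\end{proof}

\section{Applications to non-vanishing}

Let $f_1,\dots,f_n$ be as in Theorem \ref{thm:nonvan}, and put $N=N_1\cdots N_n$. Fix a finite set $\mathcal{S}$ of good primes, and let $N'$ be the product of $N$ and the primes in $\mathcal{S}$.

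We use the theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}. It states that if a self-dual cusp form on $\GL_2$ has a quadratic twist with root number $+1$ and prescribed local behaviour at finitely many places, then infinitely many such twists have non-zero central value. In particular, there are real quadratic fields $k_i$, split at $N'$, with $L(f_i/k_i,1)\neq0$.

Call a Galois extension $F/\Q$ of odd degree \emph{stable} if it is totally split at $N'$ and $L(f_i/Fk_i,1)\neq0$ for all $i$. In a cyclic extension, the $L$-function over the top field is the one over the bottom field times entire functions. Non-vanishing therefore descends along solvable Galois extensions. So Galois subfields of stable fields are stable, and $L(f_i/F,1)\neq0$ for stable $F$.

\subsection{Auxiliary data}\label{sec:aux}
Let $K$ be stable, and let $p\in\mathcal{S}$. The field $K_i=Kk_i$ is admissible. Over any totally imaginary quadratic extension of $K_i$ split above $Np$, the root number of $f_i$ is $(-1)^{[K_i:\Q]}=1$. So \cite{FH} gives infinitely many such extensions $E_i$ with $L(f_i/E_i,1)\neq0$. We choose one that is ramified at a finite prime.

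Let $M$ be the Galois closure of $E_1\cdots E_n$ over $\Q$. It is a CM field, it is a $2$-extension of $K$, and it is totally split at $Np$. It is thus linearly disjoint from the field $M'\supset\Q(\mu_p)$ cut out by $\bigoplus\rb_i$. Put $\Omega=MM'$. Let $\theta$ act on $M$ as complex conjugation and on $M'$ as the element in (G4).

By (G2) and Dickson's classification, no $\rb_i(G_{\Q(\mu_p)})$ has a composition factor of order $p$. Hence neither does $\Gal(\Omega/K(\mu_p))$. Let $S_0$ consist of the primes which divide $N'$ or ramify in $\Omega$. We are now in the setting of Proposition \ref{prop:embed}.

A $\theta$-prime splits completely in $K_i$, and the primes above it are inert in $E_i$. Its Frobenius under $\rb_i$ has determinant $1$ and trace different from $\pm2$. Consequently:
\begin{equation}\label{eq:adm}
\parbox{0.85\textwidth}{if $L/K$ is a Galois $p$-extension, totally split above $Np$ and ramified only above $\theta$-primes, then each $Lk_i/K_i$ is admissible for $f_i$ and $(K_i,E_i)$, with group $\Gal(L/K)$.}
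\end{equation}

\subsection{Arbitrary groups}

\begin{theorem}\label{thm:stable}
Every finite group $G$ whose order has all its prime factors in $\mathcal{S}$ is the Galois group of a stable field.
\end{theorem}
\begin{proof}
We argue by induction on $|G|$, starting from the stable field $\Q$. Let $G\neq1$. As $G$ is solvable, its Fitting subgroup is not contained in its Frattini subgroup. So there are a prime $p$, a normal $p$-subgroup $\Pi$ and a proper subgroup $U$ with $G=\Pi U$. Then $G$ is a quotient of $\Pi\rtimes U$, and it suffices to realize the latter group.

By induction there is a stable $K$ with group $U$. Choose data as in Section \ref{sec:aux}, and let $r$ be given by Proposition \ref{prop:recur}. Let $\Gamma\subset\Pi^{\{0,1\}^r}$ be the subgroup generated by the elements $(\pi^{\eps_j})_\eps$ with $\pi\in\Pi$ and $1\leq j\leq r$. It is preserved by the diagonal action of $U$. The projections $\phi_\eps\colon\Gamma\to\Pi$ form an $r$-cube. They are $U$-equivariant, and they are surjective for $\eps\neq0$.

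Let $L/\Q$ be the $\Gamma\rtimes U$-extension given by Proposition \ref{prop:embed}. For $\eps\neq0$, the field $L^{\ker\phi_\eps}$ is Galois over $\Q$ with group $\Pi\rtimes U$, and it is totally split at $N'$. By \eqref{eq:adm} and Proposition \ref{prop:recur}, one of these fields is stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvan}]
Let $\mathcal{S}$ be the set of prime factors of $|G|$. A stable field with group $G^m$ contains $m$ distinct stable $G$-extensions. Since $m$ is arbitrary, Theorem \ref{thm:stable} gives the first assertion.

Now let $G$ be nilpotent. Let $p$ be the least prime factor of $|G|$, and let $\Pi\leq G$ be a central subgroup of order $p$. Take a stable field $K$, cut out by a surjection $\psi\colon G_\Q\to G$, and choose data as in Section \ref{sec:aux}. Let $\mathcal{X}_0$ be the group of characters $G_\Q\to\Pi$ ramified only at $\theta$-primes. Let $\mathcal{X}$ be the subgroup, of finite index, of those which are locally trivial at $N'$. Let $\mathcal{Y}\subset\mathcal{X}$ consist of those $\chi$ for which the field cut out by $(\psi,\chi)$ is stable.

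For any $\chi_1,\dots,\chi_r\in\mathcal{X}$, the products $\chi_\eps=\prod_j\chi_j^{\eps_j}$ form an $r$-cube on the Galois group of the extension of $K$ which they cut out. By \eqref{eq:adm} and Proposition \ref{prop:recur}, for a suitable fixed $r$ we always have $\chi_\eps\in\mathcal{Y}$ for some $\eps\neq0$. It follows that finitely many translates of $\mathcal{Y}$ cover $\mathcal{X}$. Indeed, otherwise we could successively choose $\chi_j$ outside the translates $\chi_\eps^{-1}\mathcal{Y}$ with $\eps\in\{0,1\}^{j-1}$, and then no non-empty product would lie in $\mathcal{Y}$.

So finitely many translates of $\mathcal{Y}$ cover $\mathcal{X}_0$. The $\theta$-primes have positive density and are $\equiv1\bmod p$. Hence $\mathcal{X}_0$ contains $\gg Y(\log Y)^{-\kappa}$ characters of conductor at most $Y$, for some $\kappa<1$ \cite[Lemma 5.7]{KN}. A fixed translation changes conductors by a bounded factor, so the same holds for $\mathcal{Y}$.

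Let $\chi\in\mathcal{Y}$ be non-trivial. It is ramified at a prime where $\psi$ is not, so $(\psi,\chi)$ has image $G\times\Pi$, and $\psi\chi\colon G_\Q\to G$ is surjective. The field cut out by $\psi\chi$ is stable. Its discriminant is $\ll\operatorname{cond}(\chi)^{|G|(p-1)/p}$, since inertia has order $p$ at the primes dividing $\operatorname{cond}(\chi)$. Each field arises from at most $|\!\operatorname{Aut}G|$ characters. Taking $Y\asymp X^{a(G)}$ gives the lower bound.
\end{proof}

\section{Arithmetic applications}

In place of Kato's theorem, which \cite{FN} uses for abelian fields, we apply the extension of the theorem of Gross--Zagier and Kolyvagin to totally real fields.

\begin{theorem}[{\cite[Theorem A]{Zhang}}; see also \cite{Nek}]\label{thm:zhang}
Let $F$ be a totally real field of odd degree. Let $g$ be a Hilbert newform over $F$ of parallel weight $2$ and trivial character, with associated abelian variety $A_g/F$. If $L(g,1)\neq0$, then $A_g(F)$ and $\Sha(A_g/F)$ are finite.
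\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:abvar}]
The conclusion is invariant under isogeny, so we may assume that $A$ is a product of varieties $A_f$ with $f$ of weight $2$ and trivial character. Let $f_1,\dots,f_n$ be these forms together with their Galois conjugates. They all have non-zero central value. By Lemma \ref{lem:good}, Theorem \ref{thm:nonvan} applies once the prime factors of $|G|$ are large, and it gives the stated number of fields $F$ with $L(A/F,1)\neq0$. Each such $F$ is Galois of odd degree, hence totally real. By Faltings's isogeny theorem, $A_f$ is isogenous over $F$ to a power of $A_{f_F}$. Theorem \ref{thm:zhang} gives the finiteness statements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semistable}]
We check that every prime $p$ not dividing the stated product is good. Hasse's bound gives (G1). Since $p\geq11$, the representation $\rb$ is surjective \cite[Theorem 4]{Mazur}, which gives (G2) and (G4).

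Let $\ell\mid N$. As $p\nmid v_\ell(\Delta_A)$, Tate's uniformization shows that $\rb|_{G_{\Q_\ell}}$ is a twist of a ramified, hence non-split, extension of $\F_p$ by $\F_p(1)$. A non-zero map $\rb\to\rb(1)$ is either an isomorphism, or it identifies the quotient of $\rb$ with the submodule of $\rb(1)$. Either case forces $\ell^2\equiv1\bmod p$. So there is no such map, and (G3) follows by local duality.
\end{proof}

\end{document}
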